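\documentclass[12pt]{article}
\usepackage{amsfonts, amssymb, amsmath, fullpage}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rema}[thm]{Remark}
\newcommand{\pf}{{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace*{\fill}\rule{1ex}{1.4ex}\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tr}{\operatorname{Tr}}

\title{{\bf Generators and automorphisms of holomorphic vertex operator algebras}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that a strongly rational holomorphic vertex operator algebra of central
charge $c>0$ is generated by its vectors of weight at most $c/8$. The vectors of
weight less than $c/8$ already generate, with exactly one exception for each $c$,
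the algebra of the lattice $D_c^+$. Thus every nontrivial automorphism, of finite or
infinite order, moves a vector of weight $c/8$, and every even unimodular lattice of
rank $n$ is generated by its vectors of norm at most $n/4$. These bounds are optimal.
They follow from a theorem for all strongly rational vertex operator algebras: in some
module, the vertex operator of a nonzero primary vector of weight $h>0$ has a nonzero
matrix element between vectors of weight at most $2h/3+c/24$. Unitarity is not assumed.
\end{abstract}

\section{Introduction}

The moonshine module of Frenkel, Lepowsky and Meurman \cite{FLM} was built from an
automorphism and a twisted module of a lattice vertex operator algebra. It is
generated by its subspace of weight $2$, and for this reason its automorphisms can be
read off from a finite-dimensional algebra. Generators remain basic in the general
theory. Huang's construction of twisted modules \cite{H2}, which rests on the twist
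vertex operators studied in \cite{H1}, takes as its input a set of generating fields
and the action of an automorphism on them.

Much is now known about orbifolds. Fixed-point subalgebras of strongly rational vertex
operator algebras under finite groups are strongly rational, by Carnahan and Miyamoto
\cite{CM} for solvable groups and by Riesen \cite{R} in general. Dong, Jiang, Jing and
Ren \cite{DJJR} have proved the uniqueness of the moonshine module. Beyond central
charge $24$, however, holomorphic vertex operator algebras are not classified, and one
needs statements that hold for all of them. How far up must one go to find generators?
Up to what weight can an orbifold subalgebra agree with the whole algebra?

In this paper, we answer both questions exactly. Let $V$ be strongly rational and
holomorphic, of central charge $c>0$. We prove that every vector of weight $h>c/8$ is a
sum of products of two vectors of weight less than $h$. This is also true for $h=c/8$,
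unless $V$ is the algebra of the lattice $D_c^+$, for which it is false (Theorem
\ref{main}). So every proper subalgebra omits a vector of weight at most $c/8$, and the
automorphism group acts faithfully on the subspace of weight $c/8$. The subalgebra need
not be rational, and the automorphisms need not be semisimple. For lattices, we obtain
that every vector of norm greater than $n/4$ in an even unimodular lattice of rank $n$
is a sum of two shorter lattice vectors.

Finite generation is known for $C_2$-cofinite algebras \cite{GN} and for rational ones
\cite{DZ}, and it makes the automorphism group algebraic \cite{DG}. These results do not
bound the weights of the generators in terms of $c$. H\"ohn \cite{Ho1} showed that
the Virasoro subalgebra of a holomorphic algebra omits a vector of weight at most
$c/24+1$. Bounds on the lightest charged state were studied for $U(1)$ symmetries in
\cite{BDFK} and for $\Z_2$ symmetries in \cite{LS}. Extremal lattices of several small
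ranks are known to be generated by their minimal vectors; see \cite{K}. The closest
precedent for the number $c/8$ is Elkies' characterization of $\Z^n$ by its shadow
\cite{E}, together with H\"ohn's version for superalgebras \cite{Ho2}. These two
theorems concern a subobject of index two, whose character is modular. The character of
an arbitrary subalgebra need not be modular, and our proof does not use it.

Instead we use the genus-one two-point function of a hypothetical new generator. A
whole square of its Fourier coefficients vanishes. We place the two fields at $w$ and
$-w$ and divide the torus by $\pm1$. This gives a function on a sphere with four branch
points. It corresponds to a correlation function of four twist fields for the
transposition of $V\otimes V$, in the manner of Dixon, Friedan, Martinec and Shenker
\cite{DFMS}, although the proof does not depend on this interpretation. The numerator
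of this function is a binary form. The classical apolar pairing (see \cite{KR}) turns
the vanishing square into modular forms with a zero of high order at the cusp. The
valence formula makes these forms zero, and the symmetry among the four twist fields
then makes the whole function zero.

The results concern generators only. We do not determine the relations among them, and
we do not classify holomorphic vertex operator algebras.

Section 2 collects the known results that we use. In Section 3, we prove a vanishing
theorem for modular families of elliptic functions. In Section 4, we apply it to the
vertex operators of an arbitrary strongly rational algebra. The results on generators,
automorphisms and lattices are proved in Section 5.

\section{Strongly rational vertex operator algebras and trace functions}

We write $q=e^{2\pi i\tau}$ for $\tau$ in the upper half plane, and
$q^{\nu}=e^{2\pi i\nu\tau}$ for real $\nu$. Estimates $O(q^\nu)$ refer to
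$\Im\tau\to\infty$. We put $\Lambda_\tau=2\pi i(\Z+\Z\tau)$, and $\eta$ is the Dedekind
function.

\begin{defn}
{\rm A vertex operator algebra $V=\coprod_{n\ge0}V_{(n)}$ with $V_{(0)}=\C\one$ is
{\it strongly rational} if it is simple, self-contragredient, rational and
$C_2$-cofinite. We call it {\it holomorphic} if, in addition, $V$ is its only
irreducible module.}
\end{defn}

Let $V$ be strongly rational, of central charge $c$. For real $s$ we put
$V_{\le s}=\coprod_{n\le s}V_{(n)}$, and we define $V_{<s}$ similarly. A homogeneous
vector is {\it primary} if it is killed by $L(1)$ and $L(2)$, hence by all $L(n)$ with
$n>0$. By \cite{FHL}, $V$ has a nondegenerate symmetric bilinear form with
$(\one,\one)=1$ and
\begin{equation}\label{inv}
(Y(u,x)v,w)=(v,Y(e^{xL(1)}(-x^{-2})^{L(0)}u,x^{-1})w).
\end{equation}
The adjoint of $L(n)$ is $L(-n)$, and different homogeneous subspaces are orthogonal.

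Following Zhu \cite{Z}, we put
$$Y[u,z]=Y(e^{zL(0)}u,e^z-1)=\sum_{n\in\Z}u[n]z^{-n-1}.$$
There is a second grading $V=\coprod_{k\ge0}V_{[k]}$ such that
$u[n]v\in V_{[k+l-n-1]}$ for $u\in V_{[k]}$ and $v\in V_{[l]}$. Every vector of
$V_{(k)}$ is congruent modulo $V_{<k}$ to a vector of $V_{[k]}$. A primary vector of
weight $k$ lies in $V_{[k]}$.

Let $\rho:SL_2(\Z)\to GL_d(\C)$ be a representation with finite image. A {\it modular
form of weight $k$ and type $\rho$} will mean a holomorphic function $A$ from the upper
half plane to $\C^d$ such that
$$A(\gamma\tau)=(\gamma_{21}\tau+\gamma_{22})^k\rho(\gamma)A(\tau)
\qquad\mbox{for }\gamma\in SL_2(\Z).$$
We use the valence formula in the following form.

\begin{lemma}\label{valence}
Let $A$ be a modular form of integral weight $k$ and type $\rho$, all of whose
components are $O(q^\sigma)$. If $\sigma\ge k/12$, each component is a constant
multiple of $\eta^{2k}$. If $\sigma>k/12$, then $A=0$.
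\end{lemma}
\pf
The function $\eta^{2k}$ has no zeros and has weight $k$, with a character of finite
order. So the components of $A/\eta^{2k}$ are holomorphic and invariant under a
subgroup of finite index. They are bounded at $i\infty$ and their span is stable under
$SL_2(\Z)$. Hence they are bounded at every cusp, and are therefore constant. If
$\sigma>k/12$, they tend to $0$ at $i\infty$.
\epfv

The algebra $V$ has finitely many irreducible modules
$W^i=\coprod_{n\ge0}W^i_{(\lambda_i+n)}$, $i=1,\dots,d$, and the $\lambda_i$ are
rational \cite{DLM2}. Let $o(u)$ be the weight-preserving part of $Y(u,1)$, and put
$$Z_i(u,\tau)=\Tr_{W^i}o(u)q^{L(0)-c/24},\qquad \chi_i(\tau)=Z_i(\one,\tau).$$
The next theorem is due to Zhu \cite{Z}; see also \cite{DLM2}, and \cite{MT} for the
form of the Laurent expansion. The finiteness of the image of $\rho$ is due to Dong,
Lin and Ng \cite{DLN}.

\begin{thm}\label{zhu}
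Let $V$ be strongly rational.
\begin{enumerate}
\item There is a representation $\rho$ with finite image such that, for every $k$ and
every $u\in V_{[k]}$, the series $Z_i(u,\tau)$ converge to the components of a modular
form of weight $k$ and type $\rho$.
\item For $u,v\in V$ and $\zeta=e^z$, the series
$$\Tr_{W^i}Y(v,1)Y(\zeta^{L(0)}u,\zeta)q^{L(0)-c/24}$$
converges absolutely for $|q|<|\zeta|<1$. It extends to a $\Lambda_\tau$-periodic
meromorphic function of $z$ with poles only on $\Lambda_\tau$. Its Laurent expansion at
$z=0$ is $Z_i(Y[v,-z]u,\tau)$.
\end{enumerate}
\end{thm}

All lattices below are positive definite, and the {\it norm} of a vector $\alpha$ is
$(\alpha,\alpha)$. For an even lattice $L$ of rank $n$, the algebra $V_L$ is strongly
rational of central charge $n$. Its irreducible modules are the $V_{L+\beta}$ for
$\beta\in L^*/L$ \cite{D}, \cite{DLM1}, \cite{DLM2}. For $n$ divisible by $8$, put
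$$D_n=\Big\{\alpha\in\Z^n\;\Big|\;\sum\alpha_i\in2\Z\Big\},\qquad
D_n^+=D_n\cup\big(D_n+(\tfrac12,\dots,\tfrac12)\big).$$
The lattice $D_n^+$ is even and unimodular, and $D_8^+=E_8$.

The central charge of a holomorphic algebra is divisible by $8$. The following results
of Dong and Mason \cite{DM1}, \cite{DM2} will be used only for weights at most $2$ and
to identify the exceptional algebra.

\begin{thm}\label{dm}
Let $V$ be holomorphic, of central charge $c>0$.
\begin{enumerate}
\item The Lie algebra $V_{(1)}$ is reductive, of rank at most $c$. If its rank is $c$,
then $V\cong V_L$ for an even unimodular lattice $L$.
\item If $c=8$, then $V\cong V_{E_8}$. If $c=16$, then $V\cong V_{E_8\oplus E_8}$ or
$V\cong V_{D_{16}^+}$.
\end{enumerate}
\end{thm}

\section{Elliptic functions and binary forms}

No vertex operator algebra appears in this section. We fix an integer $h\ge1$.

Let $\wp$ be the Weierstrass function of $\Lambda_\tau$. With $\xi=e^w$, we have
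\begin{equation}\label{wp}
\wp(w)=\frac1{12}+\frac{\xi}{(1-\xi)^2}+\sum_{n\ge1}\left(
\frac{q^n\xi}{(1-q^n\xi)^2}+\frac{q^n\xi^{-1}}{(1-q^n\xi^{-1})^2}
-\frac{2q^n}{(1-q^n)^2}\right).
\end{equation}
Also $\wp'(w)^2=4f(\wp(w))$, where
\begin{equation}\label{cubic}
f(t)=t^3-\frac{g_2}{4}t-\frac{g_3}{4}
=\Big(t-\frac1{12}\Big)^2\Big(t+\frac16\Big)+O(q)
\end{equation}
and $g_2$, $g_3$ are scalar modular forms of weights $4$ and $6$.

Let $\mathcal E_\tau$ be the space of even $\Lambda_\tau$-periodic meromorphic
functions whose poles lie on $\Lambda_\tau$ and have order at most $2h$. For
$F\in\mathcal E_\tau$, the function $F(2w)$ has poles of order at most $2h$ on
$\frac12\Lambda_\tau$. Since $\wp'$ vanishes at the three nonzero half-periods,
$\wp'(w)^{2h}F(2w)$ has poles only on $\Lambda_\tau$, of order at most $8h$. It is even,
so
\begin{equation}\label{Q}
\wp'(w)^{2h}F(2w)=Q_F(\wp(w))
\end{equation}
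for a unique polynomial $Q_F$ of degree at most $4h$. We define a linear functional
$\mu_F$ on the polynomials in $t$ of degree at most $4h$ by
\begin{equation}\label{mu}
Q_F(X)=\mu_F\big((X-t)^{4h}\big)=\sum_{k=0}^{4h}(-1)^k\binom{4h}{k}\mu_F(t^k)X^{4h-k}.
\end{equation}
Finally we put
$$M_j(F)=\mu_F\big(t^jf(t)^h\big)\qquad\mbox{for }j=0,\dots,h.$$
These numbers depend linearly on $F$.

\begin{lemma}\label{apolar}
Fix $\tau$. If $F\in\mathcal E_\tau$ and $M_0(F)=\cdots=M_h(F)=0$, then $F=0$.
\end{lemma}
\pf
We identify a polynomial $P$ of degree at most $4h$ with the binary form
$Y^{4h}P(X/Y)$. Formula (\ref{mu}) attaches a functional to every such form $Q$; write
$\langle Q,P\rangle$ for its value on $P$. This pairing is nondegenerate, and
$$\langle(bX-aY)^{4h},P\rangle=P(a,b).$$
Since the powers of linear forms span, this formula shows that the pairing is invariant
under $SL_2(\C)$.

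Let $e_1,e_2,e_3$ be the roots of $f$, which are distinct. Put $\ell_0=Y$ and
$\ell_i=X-e_iY$ for $i=1,2,3$. For $i=0,\dots,3$, let $S_i$ be the space of forms of
degree $4h$ divisible by $\prod_{l\ne i}\ell_l^h$. The hypothesis says that
$\langle Q_F,S_0\rangle=0$.

For a half-period $w_0$, the function $\wp(w+w_0)$ is an even elliptic function of
degree $2$. Hence $\wp(w+w_0)=\gamma(\wp(w))$ for some $\gamma\in SL_2(\C)$, acting as a
M\"obius transformation. These transformations permute the four points
$\infty,e_1,e_2,e_3$ transitively. They therefore permute the spaces $S_i$
transitively, and they multiply $\ell_0\ell_1\ell_2\ell_3$ by nonzero constants. By
(\ref{Q}),
$$F(2w)=\frac{Q_F}{(4\ell_0\ell_1\ell_2\ell_3)^h}\big(\wp(w),1\big),$$
and the left-hand side is unchanged by $w\mapsto w+w_0$. So each $\gamma$ multiplies
$Q_F$ by a nonzero constant. By the invariance of the pairing,
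$\langle Q_F,S_i\rangle=0$ for all four values of $i$.

Now let $P$ be any form of degree $4h$. The rational function
$P/(\ell_0\ell_1\ell_2\ell_3)^h$ on the projective line has poles only at the four
points, of order at most $h$. By partial fractions it equals $\sum_iP_i/\ell_i^h$, where
the $P_i$ are forms of degree $h$. Thus $P\in S_0+S_1+S_2+S_3$, and
$\langle Q_F,P\rangle=0$. Hence $Q_F=0$ and $F=0$.
\epfv

We now let $\tau$ vary.

\begin{defn}\label{family}
{\rm A {\it modular family} consists of a representation
$\rho:SL_2(\Z)\to GL_d(\C)$ with finite image, real numbers $\nu_1,\dots,\nu_d$, and
functions $F_1,\dots,F_d$ of $(z,\tau)$ with $F_i(\cdot,\tau)\in\mathcal E_\tau$, subject
to two conditions:
\begin{enumerate}
\item For every $k\ge0$, the coefficients of $z^{k-2h}$ in the Laurent expansions of the
$F_i$ at $0$ form a modular form of weight $k$ and type $\rho$. Its $i$-th component is
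$q^{\nu_i}$ times a convergent power series in $q$.
\item For $\zeta=e^z$ and $|q|<|\zeta|<1$, there are absolutely convergent expansions
$$F_i(z,\tau)=q^{\nu_i}\sum_{m,n\ge0}a_i(m,n)\,\zeta^m(q/\zeta)^n.$$
\end{enumerate}
We say that the family {\it vanishes below $\sigma$} if $a_i(m,n)=0$ whenever both
$\nu_i+m<\sigma$ and $\nu_i+n<\sigma$.}
\end{defn}

\begin{prop}\label{order}
For a modular family and $0\le j\le h$, the functions $M_j(F_1),\dots,M_j(F_d)$ of
$\tau$ form a modular form of weight $6h+2j$ and type $\rho$. If the family vanishes
below $\sigma$, then $M_j(F_i)=O(q^\sigma)$ for all $i$.
\end{prop}
\pf
The coefficient of $w^{k-2}$ in $\wp(w)$ is a polynomial in $g_2,g_3$ of weight $k$.
Compare the Laurent expansions of the two sides of (\ref{Q}), starting from the highest
pole. We find that $\mu_{F_i}(t^k)$ is a linear combination of Laurent coefficients of
$F_i$, with coefficients in $\C[g_2,g_3]$ independent of $i$, and that it has total
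weight $2k$. The polynomial $t^jf(t)^h$ has weight $6h+2j$ when $t$ is given weight $2$.
This proves the first statement. It also shows that $q^{-\nu_i}\mu_{F_i}(t^k)$ is a
convergent power series in $q$.

For the second statement, fix $i$ and omit it from the notation. Let $N$ be the least
nonnegative integer with $\nu+N\ge\sigma$. Then $a(m,n)=0$ when $m<N$ and $n<N$. We
work in the ring of convergent power series in
$$\xi=e^w\qquad\mbox{and}\qquad s=q/\xi^2.$$
By the second condition in Definition \ref{family},
\begin{equation}\label{ideal1}
q^{-\nu}F(2w,\tau)=\sum_{m,n\ge0}a(m,n)\xi^{2m}s^n
\quad\mbox{lies in the ideal }(\xi^{2N},s^N).
\end{equation}
Put $y=\wp(w)-\frac1{12}$. Substituting $q=\xi^2s$ in (\ref{wp}) and in its derivative
with respect to $w$, we see that each of $y$ and $\wp'(w)$ is $\xi$ times a unit. Hence
$p=q/y^2$ is $s$ times a unit, and $(y,p)$ is another system of coordinates at the
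origin. By (\ref{Q}) and (\ref{ideal1}),
\begin{equation}\label{ideal2}
q^{-\nu}Q_F\Big(y+\frac1{12}\Big)
\quad\mbox{lies in the ideal }(y^{2h+2N},\,y^{2h}p^N).
\end{equation}

Write $\mu_F\big((t-\frac1{12})^k\big)=\sum_{n\ge0}b_{k,n}q^{\nu+n}$. By (\ref{mu}) and
$q=y^2p$, the function in (\ref{ideal2}) equals
$$\sum_{k=0}^{4h}\sum_{n\ge0}(-1)^k\binom{4h}{k}b_{k,n}\,y^{4h-k+2n}p^n.$$
Different pairs $(k,n)$ give different monomials. So $b_{k,n}\ne0$ implies $n\ge N$ or
$n\ge N-h+k/2$. Putting $\epsilon_k=\max(0,h-k/2)$, we obtain
\begin{equation}\label{moments}
\mu_F\Big(\big(t-\tfrac1{12}\big)^k\Big)=O(q^{\sigma-\epsilon_k}).
\end{equation}

On the other hand, by (\ref{cubic}), the coefficient of $(t-\frac1{12})^k$ in $f(t)$ is
both $O(1)$ and $O(q^{1-k/2})$. The coefficient of $(t-\frac1{12})^k$ in $f(t)^h$ is
therefore $O(q^{\epsilon_k})$. Since $\epsilon_k$ is nonincreasing in $k$, the same
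holds for $t^jf(t)^h$. Together with (\ref{moments}), this gives $M_j(F)=O(q^\sigma)$.
\epfv

\begin{thm}\label{vanishing}
Modular families have the following properties:
\begin{enumerate}
\item A family which vanishes below some $\sigma>2h/3$ is zero.
\item Suppose that two families both vanish below $2h/3$. Then any component of the
first and any component of the second are linearly dependent over $\C$.
\end{enumerate}
\end{thm}
\pf
For $j\le h$ we have $(6h+2j)/12\le2h/3$, with equality only for $j=h$. In Part 1,
Proposition \ref{order} and Lemma \ref{valence} therefore give $M_j(F_i)=0$ for all $i$
and $j$. Lemma \ref{apolar} then gives $F_i=0$.

In Part 2, the same two results show that each component $F$ of either family satisfies
$M_j(F)=0$ for $j<h$ and $M_h(F)\in\C\,\eta^{16h}$. So some nontrivial linear
combination of two given components, with constant coefficients, is killed by all the
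$M_j$ for every $\tau$. It is zero by Lemma \ref{apolar}.
\epfv

\section{Vertex operators between vectors of low weight}

In this section, $V$ is any strongly rational vertex operator algebra. We keep the
notation of Section 2.

\begin{prop}\label{construct}
Let $v\ne0$ be a primary vector of weight $h\ge1$, and let $s$ be real. Suppose that
$\langle w',Y(v,x)w\rangle=0$ for every $i$ and all homogeneous $w\in W^i$ and
$w'\in(W^i)'$ of weights less than $s$. Then there is a modular family
$F_1,\dots,F_d$ which vanishes below $s-c/24$ and satisfies
\begin{equation}\label{leading}
F_i(z,\tau)=\chi_i(\tau)z^{-2h}+O(z^{2-2h})\qquad\mbox{as }z\to0.
\end{equation}
\end{prop}
\pf
Since the form is nondegenerate, there is $u^0\in V_{(h)}$ with $(v,u^0)=(-1)^h$. Choose
$u\in V_{[h]}$ congruent to $u^0$ modulo $V_{<h}$. For reasons of weight, $v_nu=0$ for
$n\ge2h$, and $v_{2h-1}u=v_{2h-1}u^0\in\C\one$. By (\ref{inv}) and $L(1)v=0$,
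$$(\one,v_{2h-1}u^0)=(-1)^h(v,u^0)=1.$$
Therefore
$$Y[v,z]u=e^{hz}Y(v,e^z-1)u=z^{-2h}\one+\mbox{higher powers of }z.$$

Let $G_i(z,\tau)$ be the function attached to $u$ and $v$ in Part 2 of Theorem
\ref{zhu}, and put
$$F_i(z,\tau)=\tfrac12\big(G_i(z,\tau)+G_i(-z,\tau)\big),\qquad
\nu_i=\lambda_i-c/24.$$
Then $F_i(\cdot,\tau)\in\mathcal E_\tau$, and (\ref{leading}) holds. The coefficient of
$z^{k-2h}$ in $F_i$ is zero for odd $k$ and is $Z_i(v[2h-k-1]u,\tau)$ for even $k$.
Since $u,v\in V_{[h]}$, we have $v[2h-k-1]u\in V_{[k]}$. So Part 1 of Theorem \ref{zhu}
gives the first condition in Definition \ref{family}.

Let $\pi_n$ be the projection onto $W^i_{(\lambda_i+n)}$. From
$Y(\zeta^{L(0)}u,\zeta)=\zeta^{L(0)}Y(u,1)\zeta^{-L(0)}$ we obtain, for
$|q|<|\zeta|<1$,
$$G_i(z,\tau)=q^{\nu_i}\sum_{m,n\ge0}b_i(m,n)\zeta^m(q/\zeta)^n,\qquad
b_i(m,n)=\Tr\,\pi_nY(v,1)\pi_mY(u,1)\pi_n.$$
By periodicity, $G_i(-z,\tau)=G_i(2\pi i\tau-z,\tau)$. The substitution
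$z\mapsto2\pi i\tau-z$ preserves the region $|q|<|\zeta|<1$ and exchanges $\zeta$ with
$q/\zeta$. So the second condition holds, with
$$a_i(m,n)=\tfrac12\big(b_i(m,n)+b_i(n,m)\big).$$
If $\lambda_i+m<s$ and $\lambda_i+n<s$, then $\pi_nY(v,1)\pi_m$ and $\pi_mY(v,1)\pi_n$
are both zero by hypothesis, and hence $a_i(m,n)=0$.
\epfv

\begin{thm}\label{matrix}
Let $V$ be strongly rational, of central charge $c$, and let $v\ne0$ be a primary vector
of weight $h\ge1$. Then there are an irreducible module $W$ and homogeneous vectors
$w\in W$ and $w'\in W'$, both of weight at most
$$\frac{2h}{3}+\frac{c}{24},$$
such that $\langle w',Y(v,x)w\rangle\ne0$.
\end{thm}
\pf
Suppose not. The weights of the modules $W^i$ lie in finitely many cosets of $\Z$. So
the hypothesis of Proposition \ref{construct} holds for some $s>2h/3+c/24$. The
resulting family is zero by Part 1 of Theorem \ref{vanishing}. This contradicts
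(\ref{leading}), since $\chi_i\ne0$.
\epfv

\section{Generators, automorphisms and lattices}

We now let $V$ be holomorphic, of central charge $c>0$. For $h\ge1$, let $P_h(V)$ be the
subspace of $V_{(h)}$ spanned by the vectors $u_nw$ of weight $h$, where $n\in\Z$ and
$u,w$ are homogeneous of weights less than $h$.

\begin{lemma}\label{orth}
Let $h\ge3$, and let $v\in V_{(h)}$ be orthogonal to $P_h(V)$. Then $v$ is primary, and
$(w,Y(v,x)u)=0$ for all $u,w\in V_{<h}$.
\end{lemma}
\pf
The conformal vector has weight $2<h$, so $P_h(V)$ contains $L(-1)V_{(h-1)}$ and
$L(-2)V_{(h-2)}$. Hence $L(1)v=L(2)v=0$. By skew-symmetry and (\ref{inv}),
\begin{align*}
(w,Y(v,x)u)&=(e^{xL(1)}w,Y(u,-x)v)\\
&=\big(Y(e^{-xL(1)}(-x^{-2})^{L(0)}u,-x^{-1})e^{xL(1)}w,\;v\big).
\end{align*}
The operators $L(0)$ and $L(1)$ preserve $V_{<h}$. So the component of weight $h$ of each
coefficient of the first argument lies in $P_h(V)$, and the pairing is zero.
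\epfv

The following is our main theorem.

\begin{thm}\label{main}
Let $V$ be a strongly rational holomorphic vertex operator algebra of central charge
$c>0$.
\begin{enumerate}
\item For every integer $h>c/8$, we have $V_{(h)}=P_h(V)$. In particular, $V$ is
generated by $V_{\le c/8}$.
\item We have $V_{(c/8)}=P_{c/8}(V)$ if and only if $V\not\cong V_{D_c^+}$. In
particular, every $V\not\cong V_{D_c^+}$ is generated by $V_{<c/8}$. The algebra
$V_{D_c^+}$ is not generated by its vectors of weight less than $c/8$.
\end{enumerate}
\end{thm}
\pf
The least norm of a vector of $D_c^+$ outside $D_c$ is $c/4$. So the subalgebra
$V_{D_c}$ of $V_{D_c^+}$ contains all vectors of weight less than $c/8$, but not all
vectors of weight $c/8$. This proves the assertions about $V_{D_c^+}$.

It remains to show that if $h\ge c/8$ and $V_{(h)}\ne P_h(V)$, then $h=c/8$ and
$V\cong V_{D_c^+}$. The assertions about generation then follow by induction on the
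weight.

Suppose first that $h\le2$. Then $c$ is $8$ or $16$, and Part 2 of Theorem \ref{dm}
applies. If $h=1$, then $c=8$ and $V\cong V_{D_8^+}$. Let $h=2$. The algebras $V_{E_8}$
and $V_{E_8\oplus E_8}$ are affine, so their subspaces of weight $2$ are spanned by the
vectors $a_{-1}b$ and $a_{-2}\one$ with $a,b$ of weight $1$. This leaves only $c=16$ and
$V\cong V_{D_{16}^+}$.

Now let $h\ge3$. The form is nondegenerate on $V_{(h)}$, so there is a nonzero
$v\in V_{(h)}$ orthogonal to $P_h(V)$. By Lemma \ref{orth}, $v$ is primary and its
vertex operator has no nonzero matrix element between vectors of $V_{<h}$. Since $V$ is
the only irreducible module, Theorem \ref{matrix} gives
$$h\le\frac{2h}{3}+\frac{c}{24},$$
that is, $h\le c/8$. Thus $h=c/8$ and $c\ge24$.

To identify $V$, we apply Proposition \ref{construct} to $v$ with $s=h$. We obtain a
modular family with one component, which vanishes below $h-c/24=2h/3$. Its leading
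Laurent coefficient is the character of $V$. By the first paragraph, the same
construction applies to $V_{D_c^+}$. By Part 2 of Theorem \ref{vanishing}, the two
characters are proportional. Both begin with $q^{-c/24}$, so they are equal. In
particular,
\begin{equation}\label{dimV1}
\dim V_{(1)}=c(2c-1).
\end{equation}

A simple Lie algebra of rank $l$ and Coxeter number $\kappa$ has $l\kappa$ roots and
dimension $l(\kappa+1)$, and $\kappa\le\max(2l,30)$. Since $c\ge24$, a reductive Lie
algebra of rank at most $c-1$ therefore has dimension at most $(c-1)(2c-1)$. By
(\ref{dimV1}) and Part 1 of Theorem \ref{dm}, we have $V\cong V_L$ for an even
unimodular lattice $L$ of rank $c$ with $c(2c-2)$ roots. An irreducible simply-laced
root system of rank at most $c$ has Coxeter number at most $2c-2$, with equality only
for $D_c$. So the root system of $L$ is $D_c$. The two even unimodular overlattices of
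$D_c$ are both isometric to $D_c^+$. Hence $V\cong V_{D_c^+}$.
\epfv

We next give the consequences for orbifolds.

\begin{cor}\label{aut}
Let $V$ be as in Theorem \ref{main}.
\begin{enumerate}
\item No proper vertex subalgebra of $V$ contains $V_{\le c/8}$.
\item An automorphism of $V$ which is the identity on $V_{(c/8)}$ is the identity. A
derivation of $V$ which is zero on $V_{(c/8)}$ is zero.
\item Let $c\ge16$, and let $g\ne1$ be an automorphism which is the identity on
$V_{<c/8}$. Then $V\cong V_{D_c^+}$, and $g$ is the involution whose fixed-point
subalgebra is $V_{D_c}$.
\end{enumerate}
\end{cor}
\pf
Part 1 restates the generation statement in Theorem \ref{main}.

If $L(-1)u=0$, then $Y(u,x)$ is independent of $x$, and skew-symmetry gives $L(0)u=0$.
So $L(-1)$ is injective on $V_{(n)}$ for $n\ge1$. Automorphisms and derivations commute
with $L(-1)$. Hence an automorphism which is the identity on $V_{(c/8)}$ is the identity
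on $V_{\le c/8}$, and similarly for derivations. Fixed points of automorphisms and
kernels of derivations are subalgebras, so Part 2 follows from Part 1.

In Part 3, the fixed points of $g$ form a proper subalgebra containing $V_{<c/8}$. So we
may take $V=V_{D_c^+}$. Then $g$ fixes $V_{(1)}$, which generates $V_{D_c}$. As a
$V_{D_c}$-module, $V$ is the direct sum of $V_{D_c}$ and one inequivalent irreducible
module. By Schur's lemma, $g$ acts on the latter by a scalar. The products of vectors of
this summand lie in $V_{D_c}$ and are not all zero, so the square of the scalar is $1$.
Since $g\ne1$, the scalar is $-1$.
\epfv

\begin{cor}\label{lattice}
Let $L$ be an even lattice of rank $n$.
\begin{enumerate}
\item Every vector of $L$ of norm greater than $n/4$ is a sum of two strictly shorter
vectors of $L^*$.
\item If $L$ is unimodular, it is generated by its vectors of norm at most $n/4$. It is
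generated by its vectors of norm less than $n/4$ if and only if $L\not\cong D_n^+$.
\end{enumerate}
\end{cor}
\pf
Let $\alpha\in L$ have norm $2h>n/4$. The vector $e^\alpha\in V_L$ is primary of weight
$h$, and $2h/3+n/24<h$. By Theorem \ref{matrix}, its vertex operator has a nonzero
matrix element between two vectors of weight less than $h$ in an irreducible module. We
may take these vectors to be homogeneous for the grading by $L^*$. The matrix element
then goes from some degree $\beta$ to the degree $\beta+\alpha$. A vector of degree
$\beta$ has weight at least $(\beta,\beta)/2$. So $-\beta$ and $\beta+\alpha$ both have
norm less than $2h$. This proves Part 1.

The first statement of Part 2 follows by induction on the norm. Let $K$ be the
sublattice generated by the vectors of norm less than $n/4$. The vectors of $V_L$ whose
degrees lie in $K$ form a subalgebra containing all vectors of weight less than $n/8$.
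If $K\ne L$, then $V_L\cong V_{D_n^+}$ by Theorem \ref{main}. So $L$ has the same root
system as $D_n^+$, and $L\cong D_n^+$. Conversely, $K\subset D_n$ when $L=D_n^+$.
\epfv

\begin{rema}
{\rm For $c=24$, Theorem \ref{main} says that every holomorphic algebra other than
$V_{D_{24}^+}$ is generated in weights at most $2$, and the proof does not use the
classification at this central charge. For $c=32$ and $c=40$, where no classification is
known, the corresponding weights are $3$ and $4$.}
\end{rema}

\begin{rema}
{\rm Holomorphy cannot be dropped from Theorem \ref{main}. The strongly rational algebra
$V_{\sqrt{2N}\Z}$ has central charge $1$ and needs a generator of weight $N$. For a
general strongly rational algebra, the statement that survives is Theorem \ref{matrix},
in which the two lighter vectors may belong to other modules.}
\end{rema}

\begin{thebibliography}{DFMS}

\bibitem[BDFK]{BDFK} N. Benjamin, E. Dyer, A. L. Fitzpatrick and S. Kachru, Universal
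bounds on charged states in 2d CFT and 3d gravity, {\it J. High Energy Phys.} 08 (2016),
041.

\bibitem[CM]{CM} S. Carnahan and M. Miyamoto, Regularity of fixed-point vertex operator
subalgebras, arXiv:1603.05645.

\bibitem[DFMS]{DFMS} L. Dixon, D. Friedan, E. Martinec and S. Shenker, The conformal
field theory of orbifolds, {\it Nucl. Phys.} {\bf B282} (1987), 13--73.

\bibitem[D]{D} C. Dong, Vertex algebras associated with even lattices, {\it J. Algebra}
{\bf 161} (1993), 245--265.

\bibitem[DG]{DG} C. Dong and R. L. Griess, Jr., Automorphism groups and derivation
algebras of finitely generated vertex operator algebras, {\it Michigan Math. J.}
{\bf 50} (2002), 227--239.

\bibitem[DJJR]{DJJR} C. Dong, Z. Jiang, N. Jing and L. Ren, Uniqueness of the moonshine
vertex operator algebra, arXiv:2612.27814.

\bibitem[DLM1]{DLM1} C. Dong, H. Li and G. Mason, Regularity of rational vertex operator
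algebras, {\it Adv. Math.} {\bf 132} (1997), 148--166.

\bibitem[DLM2]{DLM2} C. Dong, H. Li and G. Mason, Modular-invariance of trace functions
in orbifold theory and generalized moonshine, {\it Comm. Math. Phys.} {\bf 214} (2000),
1--56.

\bibitem[DLN]{DLN} C. Dong, X. Lin and S.-H. Ng, Congruence property in conformal field
theory, {\it Algebra Number Theory} {\bf 9} (2015), 2121--2166.

\bibitem[DM1]{DM1} C. Dong and G. Mason, Rational vertex operator algebras and the
effective central charge, {\it Int. Math. Res. Not.} (2004), 2989--3008.

\bibitem[DM2]{DM2} C. Dong and G. Mason, Holomorphic vertex operator algebras of small
central charge, {\it Pacific J. Math.} {\bf 213} (2004), 253--266.

\bibitem[DZ]{DZ} C. Dong and W. Zhang, Rational vertex operator algebras are finitely
generated, {\it J. Algebra} {\bf 320} (2008), 2610--2614.

\bibitem[E]{E} N. D. Elkies, A characterization of the $\Z^n$ lattice, {\it Math. Res.
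Lett.} {\bf 2} (1995), 321--326.

\bibitem[FHL]{FHL} I. Frenkel, Y.-Z. Huang and J. Lepowsky, On axiomatic approaches to
vertex operator algebras and modules, {\it Mem. Amer. Math. Soc.} {\bf 104} (1993).

\bibitem[FLM]{FLM} I. Frenkel, J. Lepowsky and A. Meurman, {\it Vertex Operator Algebras
and the Monster}, Academic Press, 1988.

\bibitem[GN]{GN} M. R. Gaberdiel and A. Neitzke, Rationality, quasirationality and finite
W-algebras, {\it Comm. Math. Phys.} {\bf 238} (2003), 305--331.

\bibitem[Ho1]{Ho1} G. H\"ohn, {\it Selbstduale Vertexoperatorsuperalgebren und das
Babymonster}, Bonner Math. Schriften 286, 1996.

\bibitem[Ho2]{Ho2} G. H\"ohn, Self-dual vertex operator superalgebras with shadows of
large minimal weight, {\it Int. Math. Res. Not.} (1997), 613--621.

\bibitem[H1]{H1} Y.-Z. Huang, Twist vertex operators for twisted modules, {\it J.
Algebra} {\bf 539} (2019).

\bibitem[H2]{H2} Y.-Z. Huang, A construction of lower-bounded generalized twisted modules
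for a grading-restricted vertex (super)algebra, {\it Comm. Math. Phys.} {\bf 377}
(2020), 909--945.

\bibitem[K]{K} S. D. Kominers, Configurations of extremal even unimodular lattices,
{\it Int. J. Number Theory} {\bf 5} (2009), 457--464.

\bibitem[KR]{KR} J. P. S. Kung and G.-C. Rota, The invariant theory of binary forms,
{\it Bull. Amer. Math. Soc.} {\bf 10} (1984), 27--85.

\bibitem[LS]{LS} Y.-H. Lin and S.-H. Shao, Anomalies and bounds on charged operators,
{\it Phys. Rev.} {\bf D100} (2019), 025013.

\bibitem[MT]{MT} G. Mason and M. P. Tuite, Torus chiral $n$-point functions for free
boson and lattice vertex operator algebras, {\it Comm. Math. Phys.} {\bf 235} (2003),
47--68.

\bibitem[R]{R} A. Riesen, Associated varieties of finite-group orbifolds,
arXiv:2611.03611.

\bibitem[Z]{Z} Y. Zhu, Modular invariance of characters of vertex operator algebras,
{\it J. Amer. Math. Soc.} {\bf 9} (1996), 237--302.

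\end{thebibliography}
\end{document}
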